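\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cube}{\square_d}
\newcommand{\blam}{\bar\lambda}
\newcommand{\bmu}{\bar\mu}
\newcommand{\K}{\mathcal{K}_d}
\newcommand{\M}{\mathcal{M}}

\begin{document}
\title{Global optimality of the $d$-cube \\ among polytopes with $2d$ facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $d \ge 2$, the cube is the unique polytope of least surface area among all polytopes in $\R^d$ with given volume and at most $2d$ facets. Neither convexity nor a combinatorial type is assumed. The case $d = 3$ goes back to Fejes T\'oth; for general $d$, Osting and Viator recently proved local minimality among combinatorial cubes. The proof rests on a sharp Gaussian inequality: among intersections of $2d$ half-spaces containing a given centered ball, the circumscribed cube has the least Gaussian measure. We deduce two global results for Laplacian eigenvalues of convex polytopes with at most $2d$ facets and given volume. The first Dirichlet eigenvalue is at least $0.767$ times that of the cube, in every dimension. The first Robin eigenvalue is uniquely minimized by the cube for small positive boundary parameter, and uniquely maximized by it for small negative boundary parameter.
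\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{s:Intro}

Among domains $\Omega \subset \R^d$, the ball minimizes the first two and maximizes the third of the scale-invariant quantities
\[
I(\Omega) := \frac{P(\Omega)^d}{|\Omega|^{d-1}}, \qquad
\blam(\Omega) := |\Omega|^{2/d}\lambda_1(\Omega), \qquad
\bmu(\Omega) := |\Omega|^{2/d}\mu_1(\Omega).
\]
Here $P$ is the surface area, $\lambda_1$ the first Dirichlet eigenvalue, and $\mu_1$ the first nonzero Neumann eigenvalue. Among planar $n$-gons the role of the ball passes to the regular $n$-gon. This is classical for $I$. For $\blam$ it is the P\'olya--Szeg\H{o} conjecture, proofs of which appear in recent preprints of Li~\cite{Li} and Wang~\cite{Wang}. For $\bmu$, see Endo and Osting~\cite{EO} for convex quadrilaterals and the preprint of Luo and Xie~\cite{LX} for all $n$.

For polytopes with a prescribed number of facets in dimension $d \ge 3$, exact optimizers are rarely known, even for $I$. The regular simplex is optimal among simplices; for $\blam$ this is a result of Faifman and Polterovich~\cite{FP}. In $\R^3$, Fejes T\'oth~\cite{FT} showed that the cube and the regular dodecahedron minimize $I$ among convex polyhedra with $6$ and $12$ faces. Ball, B\"or\"oczky, and Naor~\cite{BBN} determined the minimum of $I^{1/d}$ for every dimension and number of facets up to a universal constant factor. Their account of the exactly solved cases~\cite[\S 1.1]{BBN} contains, for $2d$ facets and $d \ge 4$, only the optimality of the cube among parallelepipeds. Most recently, Osting and Viator~\cite[Theorem~1.1]{OV} proved that, among convex combinatorial cubes and modulo similarity, the unit cube $\cube := [-\frac12, \frac12]^d$ is a strict \emph{local} minimizer of $I$ and $\blam$ and a strict \emph{local} maximizer of $\bmu$.

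In this paper we obtain global statements. Let $\K$ be the class of convex polytopes in $\R^d$ with nonempty interior and at most $2d$ facets, of any combinatorial type. For $\beta \in \R$, the first Robin eigenvalue of $\Omega \in \K$ is
\begin{equation}\label{e:Robin}
\rho_\beta(\Omega) \;:=\; \min_{0 \ne f \in H^1(\Omega)} \frac{\int_\Omega |\nabla f|^2\,dx + \beta \int_{\partial\Omega} f^2\,dS}{\int_\Omega f^2\,dx}.
\end{equation}
Let $\alpha = 2.33810\ldots$ be the absolute value of the first zero of the Airy function $\mathrm{Ai}$.

\begin{theorem}\label{t:Main}
Let $d \ge 2$.
\begin{enumerate}
\item[(a)] Every $\Omega \in \K$ satisfies
\[
I(\Omega) \;\ge\; I(\cube) \;=\; (2d)^d,
\]
with equality if and only if $\Omega$ is a cube. The same is true, with equality understood up to null sets, for every bounded set $\Omega$ of finite perimeter and positive volume whose outer unit normal takes at most $2d$ values.
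\item[(b)] Every $\Omega \in \K$ satisfies $\blam(\Omega) \ge \frac{16}{27}\,\alpha^3 d > 0.767\,\blam(\cube)$.
\item[(c)] There is $\beta_d > 0$ such that every $\Omega \in \K$ of volume one that is not a cube satisfies
\[
\rho_\beta(\Omega) > \rho_\beta(\cube) \quad (0 < \beta < \beta_d), \qquad
\rho_\beta(\Omega) < \rho_\beta(\cube) \quad (-\beta_d < \beta < 0).
\]
\end{enumerate}
\end{theorem}

Part (a) is the principal result. It removes all three restrictions from~\cite[Theorem~1.1(a)]{OV}: closeness to the cube, combinatorial type, and convexity. It also extends Fejes T\'oth's theorem on the cube to every dimension. The number $2d$ cannot be increased, since cutting off a small corner of the cube lowers $I$. Part (b) shows that the cube, for which $\blam(\cube) = d\pi^2$, is globally optimal up to a factor independent of $d$. For comparison, the Faber--Krahn inequality gives a factor that tends to $e/(2\pi) = 0.432\ldots$ as $d \to \infty$. Part (c) is an exact global statement for a Laplacian eigenvalue. A result of the same kind for the ball among convex bodies, with $\beta < 0$, is due to Gavitone, Krej\v{c}i\v{r}\'ik, and Paoli~\cite{GKP}.

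\subsection*{Proof strategy for Theorem~\ref{t:Main}}

By Lindel\"of's theorem (see~\cite{BBN}), the minimization of $I$ on $\K$ reduces to minimizing the volume of a polytope circumscribed about the closed unit ball $B$ centered at the origin. We place this problem at the endpoint $t = 0$ of a family of Gaussian problems and solve the whole family.

\begin{theorem}[Gaussian inequality]\label{t:Gauss}
Let $d \ge 2$ and let $K \supset B$ be an intersection of at most $2d$ closed half-spaces in $\R^d$. For every $t \ge 0$,
\begin{equation}\label{e:Gauss}
\int_K e^{-t|x|^2/2}\,dx \;\ge\; \int_{[-1,1]^d} e^{-t|x|^2/2}\,dx .
\end{equation}
In particular, $|K| \ge 2^d$. For each $t \ge 0$, equality holds if and only if $K$ is a cube circumscribed about $B$.
\end{theorem}

As $t \to \infty$, the ratio of the two sides of~\eqref{e:Gauss} tends to $1$, and the logarithmic derivative of each side in $t$ is $-\frac12$ times a second moment. It therefore suffices to show that, for each $t$, a \emph{minimizing} set has second moment at least that of the cube. We minimize over a linear term in the exponent as well, which places the barycenter at the origin. The optimality conditions then give the identity
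\[
\Id - t\Sigma \;=\; \sum_{i=1}^{2d} c_i\, u_i \otimes u_i ,
\]
where $\Sigma$ is the covariance matrix, the $u_i$ are the facet normals, and the $c_i$ are the weighted facet areas. A one-dimensional inequality for log-concave functions bounds the variance $\Sigma u_i \cdot u_i$ from below by a multiple of $c_i$. It uses only the facet with normal $u_i$, but equality forces a second facet exactly opposite, as in the cube. The number of facets then enters through a single application of the Cauchy--Schwarz inequality.

Several ideas come from earlier work. The scheme of proving a differential inequality only at minimizers was used by Mulgund~\cite{M2} for the analogue of~\eqref{e:Gauss} for simplices, which Jin, Li, Tan, and Wang~\cite{JLTW} have since strengthened to spheres of every radius. In~\cite{M2} the differential inequality is obtained by induction on the dimension, which we do not use. Centering by an exponential tilt appears in~\cite{M1}. At $t = 0$ the identity above is Petty's isotropy condition~\cite{Petty}. Comparison with truncated exponentials is a standard tool for log-concave functions; see, for example, Fradelizi~\cite{Fra}. Second-moment bounds for centrally symmetric polytopes, with the cube extremal, were proved by Ball and Prodromou~\cite{BP}.

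\begin{remark}[Gaussian maxima]\label{r:maxima}
Let $X$ be a standard Gaussian vector in $\R^d$ and let $u_1, \ldots, u_{2d}$ be unit vectors. Taking $t = r^2$ in~\eqref{e:Gauss} gives
\[
\mathbb P\Bigl\{\max_{i \le 2d} X \cdot u_i \le r\Bigr\} \;\ge\; \mathbb P\Bigl\{\max_{k \le d} |X_k| \le r\Bigr\}
\]
for $r > 0$, and the inequality is trivial for $r \le 0$. This settles the case of $2d$ vectors in the rank-constrained problem of Mulgund~\cite[Problem~7.2]{M2}. Taking expectations shows that the regular cross-polytope has the largest mean width among convex hulls of $2d$ unit vectors.
\end{remark}

\begin{remark}[What remains open]\label{r:open}
For $d \ge 3$ we do not prove that the cube globally minimizes $\blam$ or maximizes $\bmu$, either on $\K$ or among combinatorial cubes. We expect the constant $0.767$ in Theorem~\ref{t:Main}(b) to be replaceable by $1$; Remark~\ref{r:loss} explains where the loss occurs. The constant $\beta_d$ in part (c) comes from a compactness argument and is not explicit.
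\end{remark}

\subsection*{Outline}
The one-dimensional inequality is proved in Section~\ref{s:OneD}, and Theorem~\ref{t:Gauss} in Section~\ref{s:Gauss}. Parts (a), (b), and (c) of Theorem~\ref{t:Main} follow in Sections~\ref{s:Iso}, \ref{s:Dir}, and~\ref{s:Robin}. Only Section~\ref{s:Robin} uses results of~\cite{OV}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A one-dimensional inequality}\label{s:OneD}

Fix $t \ge 0$ and put $w(s) := e^{-ts^2/2}$. Define
\begin{equation}\label{e:kappa}
\kappa(t) \;:=\; \frac{1}{w(1)}\int_{-1}^1 s^2 w\,ds, \qquad
v(t) \;:=\; \frac{\int_{-1}^1 s^2 w\,ds}{\int_{-1}^1 w\,ds} \;=\; \frac{\kappa(t)}{2 + t\kappa(t)} .
\end{equation}
The last equality follows by integrating $(sw)' = w - ts^2 w$ over $[-1,1]$.

\subsection{Truncated exponentials}

For $\ell > 0$, the function $b \mapsto \int_{-\ell}^1 s\, e^{-bs} w\,ds$ has negative derivative and tends to $\pm\infty$ as $b \to \mp\infty$. It therefore has a unique zero $b(\ell)$, which depends smoothly on $\ell$. Set
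\[
q_\ell(s) \;:=\; e^{b(\ell)(1-s)}\, w(s), \qquad M(\ell) \;:=\; \int_{-\ell}^1 s^2 q_\ell\,ds .
\]
Thus $\int_{-\ell}^1 s\,q_\ell\,ds = 0$. By symmetry $b(1) = 0$, so $M(1) = \kappa(t)\,w(1)$.

\begin{lemma}\label{l:M}
The function $b$ is decreasing. The function $M$ is strictly decreasing on $(0,1]$ and strictly increasing on $[1,\infty)$.
\end{lemma}

\begin{proof}
Differentiating $\int_{-\ell}^1 s\,q_\ell\,ds = 0$ in $\ell$ gives $b'(\ell) = -\ell\, q_\ell(-\ell)/M(\ell) < 0$. Hence
\begin{equation}\label{e:Mprime}
M'(\ell) \;=\; \ell^2 q_\ell(-\ell) + b'(\ell)\int_{-\ell}^1 s^2(1-s)\,q_\ell\,ds
\;=\; \frac{\ell\, q_\ell(-\ell)}{M(\ell)} \int_{-\ell}^1 s^2 (s + \ell - 1)\, q_\ell\,ds .
\end{equation}
Let $S$ be a random variable with density proportional to $q_\ell$ on $[-\ell, 1]$. Put $m := (\ell-1)/2$ and $Y := S + m$, so that $\E Y = m$. The last integral in~\eqref{e:Mprime} is a positive multiple of
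\[
\E\bigl[S^2(S + 2m)\bigr] \;=\; \E\bigl[(Y - m)(Y^2 - m^2)\bigr] \;=\; \Cov(Y, Y^2).
\]
The variable $Y$ ranges over the symmetric interval $|y| \le (\ell+1)/2$, where its density is proportional to $e^{\eta y} w(y)$ for some $\eta \in \R$. Its conditional expectation given $|Y|$ is therefore $|Y|\tanh(\eta|Y|)$, and
\[
m \;=\; \E\bigl[\,|Y|\tanh(\eta|Y|)\bigr], \qquad
\Cov(Y, Y^2) \;=\; \Cov\bigl(|Y|\tanh(\eta|Y|),\, |Y|^2\bigr).
\]
Both quantities have the sign of $\eta$, the second because two strictly increasing functions of a nonconstant random variable have positive covariance. So $M'(\ell)$ has the sign of $\ell - 1$.
\end{proof}

\subsection{Variance and endpoint density}

\begin{proposition}\label{p:OneD}
Let $g \colon (-\infty, 1] \to [0, \infty)$ be log-concave with $g(1) > 0$, and with bounded support if $t = 0$. Suppose that $p := g w$ is a probability density with mean zero. Then
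\begin{equation}\label{e:OneD}
\int_{-\infty}^1 s^2 p\,ds \;\ge\; \kappa(t)\, p(1).
\end{equation}
If equality holds, then $p = 0$ almost everywhere on $(-\infty, -1)$.
\end{proposition}

\begin{proof}
We divide $g$ by $g(1)$, so that $g(1) = 1$ and $\int s g w\,ds = 0$. The claim becomes $\int s^2 g w\,ds \ge M(1)$. Since the mean is zero, $g$ is positive at some negative point, and so $g(0) > 0$. Let $b_0 := \log g(0)$ and $h(s) := e^{b_0(1-s)}$. The functions $g$ and $h$ agree at $0$ and at $1$, so by log-concavity
\begin{equation}\label{e:signs}
g \le h \ \text{ on } (-\infty, 0], \qquad g \ge h \ \text{ on } [0,1].
\end{equation}
In particular $s(h - g) \le 0$ on $(-\infty, 1]$. The function $\ell \mapsto \int_{-\ell}^1 s h w\,ds$ is continuous and strictly decreasing on $[0, \infty)$ and is positive at $0$. Its limit at infinity, possibly $-\infty$, is at most $\int s g w\,ds = 0$.

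\smallskip\noindent\emph{Case 1: the limit is negative.} Then $\int_{-\ell}^1 s h w\,ds = 0$ for some finite $\ell > 0$, so $b_0 = b(\ell)$. By~\eqref{e:signs},
\[
s(s + \ell)\,\bigl(g - h\one_{[-\ell,1]}\bigr) \;\ge\; 0 \qquad \text{on } (-\infty, 1].
\]
We integrate this against $w$. Both first moments vanish, so by Lemma~\ref{l:M}
\[
\int_{-\infty}^1 s^2 g w\,ds \;\ge\; M(\ell) \;\ge\; M(1).
\]
Equality throughout requires $g = h\one_{[-\ell,1]}$ almost everywhere and $\ell = 1$.

\smallskip\noindent\emph{Case 2: the limit is zero.} Then $g = h$ almost everywhere, so the support of $g$ is unbounded and $t > 0$. For every finite $\ell$ we have $\int_{-\ell}^1 s\,e^{-b_0 s} w\,ds > 0$, that is, $b(\ell) > b_0$. Hence $b(\ell)$ decreases to a finite limit $b_*$ as $\ell \to \infty$. By dominated convergence $\int_{-\infty}^1 s\,e^{-b_* s} w\,ds = 0$. This integral is strictly decreasing in $b_*$ and also vanishes at $b_0$, so $b_* = b_0$. Dominated convergence and Lemma~\ref{l:M} now give $\int s^2 g w\,ds = \lim_{\ell \to \infty} M(\ell) > M(1)$.
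\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Gaussian measure of circumscribed polytopes}\label{s:Gauss}

For a tuple $U = (u_1, \ldots, u_{2d})$ of unit vectors, with repetitions allowed, and for $\theta \in \R^d$ and $t \ge 0$, put
\[
W(U) \;:=\; \bigcap_{i=1}^{2d}\{x \in \R^d : x \cdot u_i \le 1\}, \qquad
Z(U, \theta, t) \;:=\; \int_{W(U)} e^{\theta \cdot x - t|x|^2/2}\,dx .
\]
The set $W(U)$ contains $B$ and may be unbounded. We call the pair $(U, \theta)$ \emph{optimal at $t$} if it is a global minimizer of $Z(\cdot, \cdot, t)$; when $t = 0$ we also require that $W(U)$ be bounded. For an optimal pair we write $W := W(U)$, $F_i := W \cap \{x \cdot u_i = 1\}$, and
\[
f(x) := \frac{e^{\theta \cdot x - t|x|^2/2}}{Z(U, \theta, t)}, \qquad
\Sigma := \int_W x \otimes x\, f\,dx, \qquad
c_i := \int_{F_i} f\,dS .
\]

\subsection{First variation at an optimal pair}

\begin{lemma}\label{l:first-var}
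Let $(U, \theta)$ be optimal at $t \ge 0$. Then the $u_i$ are distinct, each $F_i$ is a facet of $W$, $\int_W x f\,dx = 0$, and
\begin{equation}\label{e:frame}
\Id - t\Sigma \;=\; \sum_{i=1}^{2d} c_i\, u_i \otimes u_i .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Distinct normals.} Suppose that $u_i = u_j$ for some $i \ne j$, and replace $u_i$ by a unit vector $u$ that does not occur in $U$. Since $u \cdot u_k < 1$ for all $k$, the point $u$ is interior to $W$. The new set $W \cap \{x \cdot u \le 1\}$ thus omits a part of $W$ of positive volume, contradicting optimality. So the $u_i$ are distinct. The point $u_i$ then satisfies all constraints but the $i$th strictly, so $F_i$ is a facet and $c_i > 0$.

\smallskip\noindent\emph{Variation of $\theta$.} The equation $\nabla_\theta Z = 0$ reads $\int_W x f\,dx = 0$.

\smallskip\noindent\emph{Variation of $u_i$.} Fix $i$ and a unit vector $\xi \perp u_i$. Let $U_\varepsilon$ be obtained from $U$ by replacing $u_i$ with $(u_i + \varepsilon\xi)/\sqrt{1 + \varepsilon^2}$. Write $x = s u_i + y$ with $y \perp u_i$, and let $W'$ be the intersection of the other $2d - 1$ half-spaces. Then, with an oriented inner integral,
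\[
\frac{Z(U_\varepsilon, \theta, t)}{Z(U, \theta, t)} - 1
\;=\; \int_{u_i^\perp} \int_1^{\sqrt{1 + \varepsilon^2} - \varepsilon\, \xi \cdot y} (\one_{W'} f)(s u_i + y)\,ds\,dy .
\]
None of the hyperplanes defining $W'$ equals $\{s = 1\}$, so $\one_{W'} f$ is continuous at $u_i + y$ for almost every $y$. We divide by $\varepsilon$ and let $\varepsilon \to 0$. For $t > 0$, dominated convergence applies with the integrable majorant $(1 + |y|)\sup_s f(su_i + y)$. For $t = 0$, it applies because only points of $W \cup W(U_\varepsilon)$ contribute, and these sets stay in a fixed ball. Indeed, $\min_{|x| = 1}\max_k x \cdot u_k$ is positive when $W$ is bounded, and it depends continuously on $U$. The limit is $-\int_{F_i} \xi \cdot x\, f\,dS$, and it must vanish. Since $\xi \perp u_i$ was arbitrary and $x \cdot u_i = 1$ on $F_i$,
\begin{equation}\label{e:centroid}
\int_{F_i} x f\,dS \;=\; c_i u_i .
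\end{equation}

\smallskip\noindent\emph{The identity.} We have $\nabla f = (\theta - tx) f$. The divergence theorem, which applies to unbounded $W$ by Gaussian decay, gives
\[
\int_W \bigl(\Id + (\theta - tx) \otimes x\bigr) f\,dx \;=\; \sum_{i=1}^{2d} u_i \otimes \int_{F_i} x f\,dS .
\]
The left side equals $\Id - t\Sigma$ because the barycenter is zero. Now~\eqref{e:frame} follows from~\eqref{e:centroid}.
\end{proof}

\subsection{The second moment of an optimal pair}

\begin{proposition}\label{p:moment}
Let $(U, \theta)$ be optimal at $t \ge 0$. Then $\tr\Sigma \ge d\,v(t)$. If equality holds, then $W$ is a cube circumscribed about $B$.
\end{proposition}

\begin{proof}
Under the probability density $\one_W f$, the variable $x \cdot u_i$ has the density
\[
p_i(s) \;=\; \frac{w(s)}{Z(U, \theta, t)} \int_{u_i^\perp} \one_W(su_i + y)\, e^{\theta \cdot (su_i + y) - t|y|^2/2}\,dy, \qquad s \le 1 .
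\]
The integrand is log-concave in $(s,y)$. By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave~\cite{Pre}, so is $p_i/w$. By Lemma~\ref{l:first-var}, $p_i$ has mean zero and $p_i(1) = c_i > 0$. Proposition~\ref{p:OneD} gives, with $\kappa := \kappa(t)$,
\begin{equation}\label{e:directional}
\Sigma u_i \cdot u_i \;\ge\; \kappa\, c_i, \qquad i = 1, \ldots, 2d .
\end{equation}

Put $\sigma := \frac1d \tr\Sigma$. The trace of~\eqref{e:frame} gives $\sum_i c_i = d(1 - t\sigma)$, so $1 - t\sigma > 0$. Next we multiply~\eqref{e:frame} by $\Sigma$ and take the trace. Using $\tr(\Sigma^2) \ge d\sigma^2$, then~\eqref{e:directional}, and then the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{e:chain}
d\sigma(1 - t\sigma) \;\ge\; \tr(\Sigma - t\Sigma^2)
\;=\; \sum_{i=1}^{2d} c_i\, \Sigma u_i \cdot u_i
\;\ge\; \kappa \sum_{i=1}^{2d} c_i^2
\;\ge\; \frac{\kappa}{2d}\, d^2 (1 - t\sigma)^2 .
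\end{equation}
Hence $2\sigma \ge \kappa(1 - t\sigma)$, which by~\eqref{e:kappa} is $\sigma \ge v(t)$.

Suppose that $\sigma = v(t)$. Then all three inequalities in~\eqref{e:chain} are equalities. The first gives $t\Sigma = t\sigma\,\Id$, and the third shows that every $c_i$ equals $(1 - t\sigma)/2$. So~\eqref{e:frame} becomes $\sum_i u_i \otimes u_i = 2\,\Id$. The second gives equality in~\eqref{e:directional} for every $i$. By Proposition~\ref{p:OneD}, $x \cdot u_i \ge -1$ on $W$ for every $i$, that is, $W = -W$. The $2d$ facet normals therefore form opposite pairs $\pm e_1, \ldots, \pm e_d$, and $\sum_{k=1}^d e_k \otimes e_k = \Id$. Thus $e_1, \ldots, e_d$ is an orthonormal basis.
\end{proof}

\subsection{Proof of Theorem~\ref{t:Gauss}}

\begin{proof}
Let $Z_0(t)$ be the right side of~\eqref{e:Gauss}, and set $D(U, \theta, t) := \log Z(U, \theta, t) - \log Z_0(t)$. If $(U, \theta)$ is optimal at $t$, then Proposition~\ref{p:moment} gives
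\begin{equation}\label{e:Dt}
\partial_t D(U, \theta, t) \;=\; -\tfrac12\bigl(\tr\Sigma - d\,v(t)\bigr) \;\le\; 0 .
\end{equation}

\smallskip\noindent\emph{Monotonicity.} We claim that $D_*(t) := \inf_{U, \theta} D(U, \theta, t)$ is nonincreasing on $(0, \infty)$. Fix $0 < t_0 < T$ and $\varepsilon > 0$. The function $D$ is continuous for $t > 0$ by dominated convergence, since $\one_{W(U_n)} \to \one_{W(U)}$ off finitely many hyperplanes when $U_n \to U$. Since $W(U) \supset B = -B$,
\begin{equation}\label{e:ball}
Z(U, \theta, t) \;\ge\; \int_B \cosh(\theta \cdot x)\, e^{-t|x|^2/2}\,dx ,
\end{equation}
which tends to infinity with $|\theta|$, uniformly in $U$ and $t \le T$. So $D(U, \theta, t) - \varepsilon t$ attains a minimum over all $U$, all $\theta$, and $t \in [t_0, T]$. At a minimizing triple, $(U, \theta)$ is optimal at $t$, and by~\eqref{e:Dt} the $t$-derivative of $D - \varepsilon t$ is negative. This forces $t = T$. Hence $D_*(t_0) - \varepsilon t_0 \ge D_*(T) - \varepsilon T$, and the claim follows as $\varepsilon \to 0$.

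\smallskip\noindent\emph{The inequality.} By~\eqref{e:ball},
\[
D_*(T) \;\ge\; \log \frac{\int_B e^{-T|x|^2/2}\,dx}{\int_{\R^d} e^{-T|x|^2/2}\,dx} \;\longrightarrow\; 0 \qquad (T \to \infty).
\]
Thus $D_* \ge 0$ on $(0, \infty)$, that is,
\begin{equation}\label{e:tilted}
Z(U, \theta, t) \;\ge\; Z_0(t) \qquad \text{for all } U \text{ and } \theta .
\end{equation}
By monotone convergence, \eqref{e:tilted} holds at $t = 0$ as well. Given $K$, let $U$ list the outer normals of its half-spaces, completed by arbitrary unit vectors if there are fewer than $2d$. Since $K \supset B$, we have $K \supset W(U)$, and~\eqref{e:Gauss} follows from~\eqref{e:tilted} with $\theta = 0$.

\smallskip\noindent\emph{Equality.} Suppose that equality holds in~\eqref{e:Gauss} at some $t \ge 0$. Then $K = W(U)$, both sets being closed and convex with nonempty interior, and $D(U, 0, t) = 0$. If $t = 0$, then $K$ has finite volume and so is bounded. By~\eqref{e:tilted}, the pair $(U, 0)$ is optimal at $t$. The function $D(U, 0, \cdot)$ is nonnegative and vanishes at $t$, so its right derivative at $t$ is nonnegative. Equality therefore holds in~\eqref{e:Dt}, and $K$ is a circumscribed cube by Proposition~\ref{p:moment}. The converse follows from rotation invariance.
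\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The isoperimetric ratio}\label{s:Iso}

To cover nonconvex sets we use the Wulff inequality~\cite{Tay, FM} in place of Lindel\"of's theorem. Let $W$ be a convex body with the origin in its interior and with support function $h_W$. Let $\Omega$ be a set of finite perimeter with $0 < |\Omega| < \infty$, reduced boundary $\partial^*\Omega$, and outer unit normal $\nu$. Then
\begin{equation}\label{e:Wulff}
\int_{\partial^*\Omega} h_W(\nu)\,dS \;\ge\; d\,|W|^{1/d}\,|\Omega|^{(d-1)/d},
\end{equation}
with equality only if $\Omega$ is, up to a null set, a translate of a positive multiple of $W$.

\begin{proof}[Proof of Theorem~\ref{t:Main}(a)]
Let $u_1, \ldots, u_N$, with $N \le 2d$, be the values that $\nu$ takes on sets of positive area, and let $a_1, \ldots, a_N > 0$ be these areas. Put $W := \bigcap_i \{x \cdot u_i \le 1\}$.

We first check that $W$ is bounded. Otherwise there is a unit vector $\xi$ with $\xi \cdot u_i \le 0$ for all $i$. The divergence theorem gives $\sum_i a_i u_i = 0$, so $\xi \cdot u_i = 0$ for all $i$. The divergence theorem for the field $(\xi \cdot x)\,\xi$ then gives $|\Omega| = 0$, a contradiction.

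Since $u_i \in W$, we have $h_W(u_i) = 1$, so the left side of~\eqref{e:Wulff} is $P(\Omega)$. By~\eqref{e:Wulff} and Theorem~\ref{t:Gauss} with $t = 0$,
\[
I(\Omega) \;\ge\; d^d\,|W| \;\ge\; (2d)^d .
\]
If equality holds, then $W$ is a cube and $\Omega$ is homothetic to $W$ up to a null set. Conversely, every cube has $I = (2d)^d$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Laplace--Dirichlet eigenvalue}\label{s:Dir}

The operator $-\frac{d^2}{ds^2} + s$ on $(0, \infty)$, with a Dirichlet condition at $0$, has the positive ground state $\mathrm{Ai}(s - \alpha)$ and lowest eigenvalue $\alpha$; see~\cite[\S 9.9]{DLMF} for the value of $\alpha$. After rescaling, for $\tau > 0$ and $\phi \in H^1_0(0, \infty)$,
\begin{equation}\label{e:Airy}
\int_0^\infty \bigl(\phi'^2 + \tau^3 s\,\phi^2\bigr)\,ds \;\ge\; \alpha\,\tau^2 \int_0^\infty \phi^2\,ds .
\end{equation}
We use~\eqref{e:Airy} to find a large ball inside a linear image of $\Omega$. The image is chosen to make the gradient of the eigenfunction isotropic, as it is in the Faber--Krahn position of~\cite{FP}.

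\begin{proof}[Proof of Theorem~\ref{t:Main}(b)]
Let $\psi$ be the $L^2$-normalized first Dirichlet eigenfunction of $\Omega$, extended by zero. The matrix $J := \int \nabla\psi \otimes \nabla\psi\,dx$ has trace $\lambda_1(\Omega)$. It is positive definite, because a nonzero function of compact support cannot be constant in any direction. Put
\[
\Omega' := J^{1/2}\Omega, \qquad \varphi(y) := (\det J)^{-1/4}\,\psi(J^{-1/2}y), \qquad y_0 := \int y\,\varphi^2\,dy .
\]
Then $\varphi \in H^1_0(\Omega')$, $\int \varphi^2\,dy = 1$, and $\int \nabla\varphi \otimes \nabla\varphi\,dy = \Id$. The point $y_0$ is interior to $\Omega'$.

Consider a facet of $\Omega'$, and let $s(y)$ be the distance from $y \in \Omega'$ to its hyperplane. Apply~\eqref{e:Airy} on the lines normal to this hyperplane and integrate over these lines. Since $s$ is affine on $\Omega'$, the result is
\[
1 + \tau^3 s(y_0) \;\ge\; \alpha\,\tau^2 \qquad \text{for all } \tau > 0 .
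\]
The choice $\tau = 2\alpha/(3s(y_0))$ gives $s(y_0) \ge r := (4\alpha^3/27)^{1/2}$. This holds for every facet, so $\Omega'$ contains the ball of radius $r$ about $y_0$. By Theorem~\ref{t:Gauss}, $|\Omega'| \ge (2r)^d$. The inequality of arithmetic and geometric means now gives
\[
\blam(\Omega) \;=\; |\Omega|^{2/d}\tr J \;\ge\; d\,|\Omega|^{2/d}(\det J)^{1/d} \;=\; d\,|\Omega'|^{2/d} \;\ge\; 4r^2 d \;=\; \tfrac{16}{27}\,\alpha^3 d .
\]
Finally, $\alpha > 2.338$ gives $\frac{16}{27}\alpha^3 > 7.573 > 0.767\,\pi^2$.
\end{proof}

\begin{remark}[The loss in the constant]\label{r:loss}
When $\Omega$ is a cube, every step above is an equality except the use of~\eqref{e:Airy}. There $s(y_0) = \pi/2$, whereas $r = 1.376\ldots$. Inequality~\eqref{e:Airy} takes account of only one facet at a time, and its extremal function, unlike that of Proposition~\ref{p:OneD}, has unbounded support.
\end{remark}

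%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Laplace--Robin eigenvalue}\label{s:Robin}

For $\Omega$ of volume one, put $G(\beta, \Omega) := \rho_\beta(\Omega)/\beta$ when $\beta \ne 0$, and $G(0, \Omega) := P(\Omega)$. Both inequalities of Theorem~\ref{t:Main}(c) say that $G(\beta, \Omega) > G(\beta, \cube)$. We first prove this near the cube, and then use Theorem~\ref{t:Main}(a) to exclude all other competitors.

\subsection{Polytopes near the cube}

Following~\cite{OV}, for small $\delta \in (\R^d)^{2^d}$ let $\Omega_\delta$ be the image of $\cube$ under the multilinear map that displaces its vertices by $\delta$. By~\cite[Lemma~2.1, Propositions~2.5 and~3.2]{OV}, there is a smooth manifold $\M$ of displacements, passing through $0$, with the following properties.
\begin{enumerate}
\item[(i)] Every convex combinatorial cube with vertices close to those of $\cube$ is similar to $\Omega_\delta$ for some $\delta \in \M$ close to $0$.
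\item[(ii)] Every smooth function of $\delta$ that is invariant under the symmetries of the cube is critical on $\M$ at $0$.
\item[(iii)] The Hessian of $\delta \mapsto I(\Omega_\delta)$ on $\M$ at $0$ is positive definite.
\end{enumerate}

\begin{lemma}\label{l:Robin-local}
The function $H(\beta, \delta) := G\bigl(\beta, |\Omega_\delta|^{-1/d}\Omega_\delta\bigr)$ is smooth near $(0,0)$. There is $\varepsilon > 0$ such that $H(\beta, \delta) > H(\beta, 0)$ whenever $|\beta| < \varepsilon$, $\delta \in \M$, and $0 < |\delta| < \varepsilon$.
\end{lemma}

\begin{proof}
Pulled back to $\cube$, the numerator and denominator of~\eqref{e:Robin} are bounded quadratic forms on $H^1(\cube)$ that depend analytically on $(\beta, \delta)$. At $(0,0)$ the lowest eigenvalue is simple and isolated, so it is analytic in $(\beta, \delta)$ nearby~\cite[Ch.~VII]{Kato}. At $\beta = 0$ it vanishes and the eigenfunction is constant. Its $\beta$-derivative there is thus the perimeter of the normalized body. Hence $H$ is smooth and $H(0, \delta) = I(\Omega_\delta)^{1/d}$.

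Work in a chart of $\M$ centered at $0$. By (ii), the origin is a critical point of $H(\beta, \cdot)$ for every small $\beta$. By (iii), the Hessian of $H$ in $\delta$ is positive definite at $(0,0)$, and by continuity it remains so in a neighborhood of $(0,0)$. Taylor's theorem gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{t:Main}(c)}

\begin{proof}
Suppose that the statement fails. Then there are nonzero $\beta_n \to 0$, which we may take of one sign, and $\Omega_n \in \K$ of volume one, none of them a cube, such that
\begin{equation}\label{e:contra}
G_n \;:=\; G(\beta_n, \Omega_n) \;\le\; G(\beta_n, \cube) \;\longrightarrow\; 2d .
\end{equation}
We use the following standard fact. If convex bodies of volume one have bounded perimeter, or minimal width bounded below, then their inradii are bounded below and their diameters are bounded above. After translation, they then lie between two fixed balls centered at the origin.

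\smallskip\noindent\emph{Step 1: $\limsup P(\Omega_n) \le 2d$.} If $\beta_n < 0$, the constant test function in~\eqref{e:Robin} gives $G_n \ge P(\Omega_n)$, and the claim follows from~\eqref{e:contra}.

Let $\beta_n > 0$, and let $L_n$ be the minimal width of $\Omega_n$. On an interval $[0, L]$ we have $\int \phi^2 \le 2L\,\phi(0)^2 + L^2 \int \phi'^2$. Integrating this over the chords in the direction of minimal width gives
\[
\int_{\Omega_n} f^2\,dx \;\le\; 2L_n \int_{\partial\Omega_n} f^2\,dS + L_n^2 \int_{\Omega_n} |\nabla f|^2\,dx, \qquad f \in H^1(\Omega_n).
\]
Hence $G_n \ge \min\{(2L_n)^{-1}, (\beta_n L_n^2)^{-1}\}$, and by~\eqref{e:contra} the $L_n$ are bounded below. So the $\Omega_n$ lie between two fixed balls and are uniformly bi-Lipschitz images of $B$. The Poincar\'e and trace inequalities therefore hold with a constant $C$ independent of $n$:
\[
\|g\|_{L^2(\Omega_n)}^2 + \|g\|_{L^2(\partial\Omega_n)}^2 \;\le\; C\,\|\nabla g\|_{L^2(\Omega_n)}^2 \qquad \text{whenever } \int_{\Omega_n} g\,dx = 0 .
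\]
Normalize the positive first Robin eigenfunction as $1 + g_n$, with $g_n$ of mean zero, and put $E_n := \|\nabla g_n\|^2_{L^2(\Omega_n)}$. Then
\[
E_n + \beta_n \|1 + g_n\|_{L^2(\partial\Omega_n)}^2 \;=\; \beta_n G_n \bigl(1 + \|g_n\|^2_{L^2(\Omega_n)}\bigr) \;\le\; \beta_n G_n (1 + C E_n).
\]
Since $\beta_n G_n \to 0$, this gives $E_n \to 0$. By the triangle inequality in $L^2(\partial\Omega_n)$, it also gives
\[
P(\Omega_n)^{1/2} \;\le\; \bigl(G_n(1 + CE_n)\bigr)^{1/2} + (CE_n)^{1/2},
\]
and the claim again follows from~\eqref{e:contra}.

\smallskip\noindent\emph{Step 2: convergence to a cube.} By Step 1, for either sign we may assume that the $\Omega_n$ lie between two fixed balls. Write $\Omega_n$ as an intersection of $2d$ supporting half-spaces, with repetitions if needed, and pass to a subsequence along which these half-spaces converge. Then $\Omega_n$ converges in the Hausdorff metric to the intersection $\Omega_\infty \in \K$ of the limiting half-spaces. Volume and perimeter are continuous on convex bodies, so $|\Omega_\infty| = 1$ and $P(\Omega_\infty) \le 2d$. By Theorem~\ref{t:Main}(a), $\Omega_\infty$ is a unit cube, which we may take to be $\cube$.

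The $2d$ limiting half-spaces must then be those of the $2d$ facets of $\cube$. Since the cube is a simple polytope, $\Omega_n$ is a combinatorial cube for large $n$, and its vertices converge to those of $\cube$. By (i), $\Omega_n$ is similar to $\Omega_{\delta_n}$ with $\delta_n \in \M$ and $\delta_n \to 0$. Moreover $\delta_n \ne 0$, because $\Omega_n$ is not a cube. Lemma~\ref{l:Robin-local} now gives $G_n > G(\beta_n, \cube)$ for large $n$, contradicting~\eqref{e:contra}.
\end{proof}

\end{document}
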